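# The Yang–Lee edge singularity above six dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Above the critical temperature, the Lee–Yang zeros of the Ising model begin at a nonzero imaginary field $i\theta_c$. In 1978, Fisher predicted that the singularity at this edge has mean-field exponents in dimensions $d>6$. We prove the prediction, at any fixed temperature above the mean-field critical temperature, for sufficiently spread-out models in all dimensions $d>6$ and for the nearest-neighbour model in sufficiently high dimensions. The fraction of zeros within distance $u$ of the edge is asymptotic to a multiple of $u^{3/2}$, and the truncated two-point function at the edge is asymptotic to a multiple of $|x|^{-(d-2)}$. Although the Gibbs weights are complex, Euler's product for $\cosh$ turns the two-point function into a sum over positively weighted self-repelling walks. We derive a convolution equation for this sum and analyse it by the $L^p$ deconvolution method of Liu and Slade.

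## 1 The Yang–Lee edge

### 1.1 Introduction

Lee and Yang proved in 1952 that the partition function of a ferromagnetic Ising model can vanish only at an imaginary magnetic field $h=i\theta$ [17]. Above the critical temperature, the limiting distribution of the zeros has a gap $(-\theta_c,\theta_c)$. Kortman and Griffiths [15] found numerically that the density of zeros behaves like a power $(\theta-\theta_c)^\sigma$ at the end of the gap. Fisher [8] then argued that this *Yang–Lee edge* is a critical point in its own right, described by a $\varphi^3$ theory with imaginary coupling. He predicted that the upper critical dimension is six, and that $\sigma=\frac12$ and $\eta=0$ for $d>6$. The same universality class is believed to contain repulsive gases at negative activity [16, 21] and, two dimensions higher, branched polymers [20]. For $d=2$, conformal field theory predicts $\sigma=-\frac16$ [5].

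Much less has been proved. The exponent can be computed in solvable cases such as $d=1$ and the complete graph. On $\mathbb Z^d$, the gap is open above the critical temperature [19], the first zero is monotone in the couplings [4], and it converges to a singularity of the free energy [14]. Brydges and Imbrie [2] proved the correspondence between continuum repulsive gases and branched polymers, and Hara and Slade [11] proved mean-field behaviour for lattice trees and animals in high dimensions. Neither result applies to the Ising model. We know of no previous determination of $\sigma$ or $\eta$ for a finite-range Ising model in any dimension $d\ge2$.

At zero field, the high-dimensional Ising model can be treated by reflection positivity [9], by the lace expansion [22], or by the recent random walk method of [7]. These approaches use the positivity of the Gibbs weights, which is lost when $h=i\theta$. The Gaussian deconvolution method of Liu and Slade [18], which simplified work of Hara [10], is indifferent to signs. It controls the solution of $F*H=\delta$ by comparing $1/\hat F$ with a reference function and estimating derivatives in $L^p$ with Hölder's inequality. To use it at the Yang–Lee edge, one needs a convolution equation there.

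In this paper we construct such an equation and prove Fisher's prediction. The main new observation is that, near the edge, the Ising model is exactly a hard-core polymer gas in which every activity is negative. This gives a walk representation with positive weights. The idea of [18] then enters three times: it closes our bootstrap argument, it improves weak decay estimates to nearly optimal ones, and it gives the final asymptotic formula.

Several other ingredients are borrowed. Representations of spin systems by paths and loops go back to Symanzik and to [1]. Our recursion for ratios of partition functions is standard for repulsive gases [23], and its unfolding along self-avoiding walks is as in [24]. Our version of the lace expansion [3] follows the expansion for self-interacting walks of van der Hofstad and Holmes [12]. The iterative improvement of decay estimates is due to Hara [10], and was developed in $L^p$ in [6].

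**Notation:** The symbols $\vee$ and $\wedge$ denote maximum and minimum, $[\![x]\!]=|x|\vee1$, and $\delta$ is the indicator of the origin. We set $\hat f(k)=\sum_xf(x)e^{ik\cdot x}$ for $k\in\mathbb T^d=(-\pi,\pi]^d$. A function on $\mathbb Z^d$ is *symmetric* if it is invariant under permutations and sign changes of the coordinates. The constants $C,c$, and those implied by $\lesssim$, may depend on the numbers $\beta_1,\beta_2$ below, on $d$ in the spread-out case, and on a constant $K$ or $K_1$ appearing in a hypothesis. They are otherwise uniform in the model and in $\theta$. Constants implied by $O(\cdot)$ may depend on the model.

### 1.2 Edge singularity theorem

Let $\Omega$ be either $\{x\in\mathbb Z^d:|x|=1\}$ (the nearest-neighbour model) or $\{x\in\mathbb Z^d:0<\|x\|_\infty\le L\}$ (the spread-out model). Let $D=|\Omega|^{-1}\mathbf 1_\Omega$ and $J=\beta D$. For finite $V\subset\mathbb Z^d$ and $h\in\mathbb C^V$, define
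$$
Z_V(h)=2^{-|V|}\sum_{\varphi\in\{\pm1\}^V}\exp\Big(\frac12\sum_{x,y\in V}J(x-y)\varphi_x\varphi_y+\sum_{x\in V}h_x\varphi_x\Big). \tag{1.1}
$$
Where $Z_V\neq0$, the magnetisation $\langle\varphi_x\rangle_{V,h}$ and the truncated two-point function $\langle\varphi_x;\varphi_y\rangle_{V,h}$ are the first and second partial derivatives of $\log Z_V$. In this normalisation the critical inverse temperature is at least $1$, and it tends to $1$ as $d\to\infty$ or $L\to\infty$ [9, 22].

**Assumption 1.1.** We fix $0<\beta_1\le\beta_2<1$ and let $\beta\in[\beta_1,\beta_2]$. Either the model is nearest-neighbour with $d\ge d_0(\beta_1,\beta_2)$, or it is spread-out with $d>6$ and $L\ge L_0(d,\beta_1,\beta_2)$. Here $d_0>6$ and $L_0$ are sufficiently large.

Our main result is the following theorem, which is proved in Section 2.

**Theorem 1.2 (Edge singularity).** *Under Assumption 1.1, there are $0<\theta_0<\theta_c\le\frac\pi2$ and $A_1,A_2,A_3>0$ with the following properties.*

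*(i) $Z_V(i\theta)>0$ for all finite $V$ and all $|\theta|\le\theta_c$. For $\theta\in[\theta_0,\theta_c]$, the quantities $-i\langle\varphi_0\rangle_{V,i\theta}$ and $\langle\varphi_0;\varphi_x\rangle_{V,i\theta}$ are nonnegative, and they increase to finite limits $\mu(\theta)$ and $G_\theta(x)$ as $V\uparrow\mathbb Z^d$. For $\theta<\theta_c$ we have $\mu'(\theta)=\sum_xG_\theta(x)$.*

*(ii) As $\theta\uparrow\theta_c$,*
$$
\sum_xG_\theta(x)\sim\frac{A_1}{(\theta_c-\theta)^{1/2}},\qquad
\bigg(\frac{\sum_x|x|^2G_\theta(x)}{\sum_xG_\theta(x)}\bigg)^{1/2}\sim\frac{A_2}{(\theta_c-\theta)^{1/4}}. \tag{1.2}
$$

*(iii) For every $s<(d-6)\wedge2$,*
$$
G_{\theta_c}(x)=\frac{A_3}{[\![x]\!]^{d-2}}+O\Big(\frac1{[\![x]\!]^{d-2+s}}\Big). \tag{1.3}
$$

Equation (1.3) is the statement that $\eta=0$. To obtain $\sigma$, we recall that the Lee–Yang theorem gives
$$
Z_V(i\theta)=Z_V(0)\prod_{j=1}^{|V|}\frac{\sin(t_j-\theta)}{\sin t_j},\qquad t_j\in(0,\pi). \tag{1.4}
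$$
It is a classical consequence of the existence of the free energy that $|V|^{-1}\sum_j\delta_{t_j}$ converges weakly as $V\uparrow\mathbb Z^d$ along boxes. We call the limit $\nu$.

**Corollary 1.3.** *Under Assumption 1.1, $\nu([0,\theta_c))=0$ and*
$$
\nu([\theta_c,\theta_c+u])\sim\frac{4A_1}{3\pi}u^{3/2}\qquad(u\downarrow0). \tag{1.5}
$$

*Proof.* By Theorem 1.2(i), every $t_j$ lies in $[\theta_c,\pi-\theta_c]$. We differentiate the logarithm of (1.4) twice, divide by $|V|$, and use the monotone convergence in Theorem 1.2(i). This gives
$$
\sum_xG_\theta(x)=\int\frac{\nu(dt)}{\sin^2(t-\theta)}\qquad(\theta_0\le\theta<\theta_c).
$$
Let $N(u)=\nu([\theta_c,\theta_c+u])$. Replacing the sine by its argument changes the integral by $O(1)$, so $\int(u+v)^{-2}dN(u)\sim A_1v^{-1/2}$ as $v\downarrow0$. In particular, $N(u)=O(u^{3/2})$ for all $u>0$.

The functions $N_v(u)=v^{-3/2}N(vu)$ are therefore uniformly $O(u^{3/2})$. For each $t>0$, they satisfy $2\int_0^\infty(u+t)^{-3}N_v(u)\,du\to A_1t^{-1/2}$ as $v\downarrow0$. By Helly's theorem, dominated convergence, and uniqueness for the Stieltjes transform, every subsequential limit of $N_v$ equals $\frac{4A_1}{3\pi}u^{3/2}$. Setting $u=1$ gives (1.5). ∎

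Thus $\sigma=\frac12$ in the integrated sense. We do not prove that $\nu$ has a density. Also, $d_0$ and $L_0$ depend on the temperature, so we do not describe the crossover to the zero-field critical point on a fixed lattice.

### 1.3 Gaussian deconvolution

We use the following result of Liu and Slade [18, Corollary 1.3].

**Theorem 1.4.** *Let $d>2$ and $\rho>\rho_d=0\vee\frac{d-8}2$. Let $F,g$ be real and symmetric, with $F(x)=O([\![x]\!]^{-(d+2+\rho)})$ and $g(x)=O([\![x]\!]^{-(d+(\rho\wedge2))})$. Suppose that $\hat F(0)=0$ and that $\hat F(k)/|k|^2$ is bounded below by a positive constant. Then, for every $s<(\rho-\rho_d)\wedge2$,*
$$
\int_{\mathbb T^d}\frac{\hat g(k)e^{-ik\cdot x}}{\hat F(k)}\frac{dk}{(2\pi)^d}
=\frac{d\,\Gamma(\frac{d-2}2)}{2\pi^{d/2}}\,\frac{\hat g(0)}{\Delta\hat F(0)}\,\frac1{[\![x]\!]^{d-2}}+O\Big(\frac1{[\![x]\!]^{d-2+s}}\Big).
$$

## 2 Proof of edge singularity Theorem 1.2

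### 2.1 Outline of proof

**Recovering positivity.** Factorising $\cosh h$ into quadratic factors turns (1.1) into a gas of mutually avoiding paths and cycles. At $h=i\theta$, paths have negative weight and cycles have positive weight. Cutting an edge of a cycle gives a path on the same set of points, with a factor $J$ replaced by $\theta^2$. When $|\Omega|$ is large the paths dominate, and every set of points has negative total activity.

**Convolution equation.** The response of this gas to a change of field is a sum over self-repelling walks. Let $H$ be the two-point function of these walks. The repulsion between two parts of a walk is bounded by $H$ itself. The lace expansion therefore gives $F*H=\delta$, with $F$ bounded by ladder diagrams built from $H$.

**Deconvolution.** Ladders are controlled by $\|H\|_{3/2}$, and $|x|^{-(d-2)}$ lies in $\ell^{3/2}$ precisely when $d>6$. Conversely, we bound this norm by estimating two derivatives of $1/\hat F$ in $L^p$. A continuity argument then gives bounds that are uniform up to the edge.

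Throughout, we set $R=\max_{x\in\Omega}|x|$ and use the standard estimate
$$
1-\hat D(k)\gtrsim\mathcal E(k),\qquad\mathcal E(k)=1\wedge\frac{R^2|k|^2}d. \tag{2.1}
$$
For the nearest-neighbour model this follows from $1-\cos t\ge2t^2/\pi^2$ on $[-\pi,\pi]$. For the spread-out model, see [13].

### 2.2 Reduction to a convolution equation

**Proposition 2.1.** *Under Assumption 1.1, there are $0<\theta_0<\theta_c\le\frac\pi2$ for which Theorem 1.2(i) holds, and $G_\theta$ has finite second moment for $\theta\in[\theta_0,\theta_c)$. For $\theta\in[\theta_0,\theta_c]$ there are real symmetric functions $F_\theta,g_\theta,e_\theta$ such that*
$$
G_\theta(x)=e_\theta(x)+\int_{\mathbb T^d}\frac{\hat g_\theta(k)e^{-ik\cdot x}}{\hat F_\theta(k)}\frac{dk}{(2\pi)^d} \tag{2.2}
$$
*and the following hold.*

*(i) The three functions have finite norm $\sum_x[\![x]\!]^2|\cdot|$, and they converge in this norm to their values at $\theta_c$ as $\theta\uparrow\theta_c$. Also, $\hat g_\theta(0)\gtrsim1$ and $\hat F_\theta(k)-\hat F_\theta(0)\gtrsim\mathcal E(k)$.*

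*(ii) $\hat F_\theta(0)>0$ for $\theta<\theta_c$, and $\hat F_\theta(0)\sim(2\lambda(\theta_c-\theta))^{1/2}$ as $\theta\uparrow\theta_c$, for some $\lambda>0$.*

*(iii) Let $H$ be the inverse Fourier transform of $1/\hat F_{\theta_c}$. If $H(x)=O([\![x]\!]^{-\alpha})$ for some $\alpha\ge0$, then $F_{\theta_c}$, $g_{\theta_c}$ and $e_{\theta_c}$ are $O([\![x]\!]^{-2\alpha})$.*

Part (iii) converts decay of $H$ into decay of $F$. The next lemma goes in the other direction, under weaker hypotheses than Theorem 1.4. Its proof uses the decomposition of [18], with a truncation of $F$ as the reference.

**Lemma 2.2.** *Let $d>4$. Let $F$ be symmetric, with $\sum_x|x|^2|F(x)|<\infty$ and $\hat F(k)\ge c_0|k|^2$ for some $c_0>0$. Suppose that $F(x)=O([\![x]\!]^{-b})$. Let $p\in(1,2]$ with $p<d/4$, and let $p'$ be its conjugate exponent. Then the inverse Fourier transform of $1/\hat F$ is $O([\![x]\!]^{-\alpha})$ for every $\alpha<(d-2)\wedge(\frac b{p'}+\frac2p)$.*

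*Proof.* For large $T$, let $F_T=F\mathbf 1_{|x|\le T}$ and $E=F_T-F$. Then $\|E\|_1=O(T^{-2})$ and $\|E\|_\infty=O(T^{-b})$, so $\|E\|_p=O(T^{-2/p-b/p'})$. Choose $B$, independent of $T$, so that $\hat F_T(k)\ge\frac12c_0|k|^2$ for $|k|\ge B/T$. Let $\phi$ be a smooth cutoff which vanishes for $|k|\le B/T$, equals $1$ for $|k|\ge2B/T$, and has $n$th derivatives $O(T^n)$. We write
$$
\frac1{\hat F}=\frac\phi{\hat F_T}+\frac{\phi\hat E}{\hat F_T\hat F}+\frac{1-\phi}{\hat F}.
$$
The last term has $L^1$ norm $O(T^{2-d})$. Since $|k|^{-4}\in L^p$, the Hölder and Hausdorff–Young inequalities show that the middle term has $L^1$ norm $O(\|E\|_p)$.

By symmetry $\nabla\hat F_T=O(|k|)$, and derivatives of $\hat F_T$ of order $n\ge2$ are $O(T^{n-2})$. Hence $\nabla^n\hat F_T/\hat F_T=O(T^n)$ on the support of $\phi$, for every $n$. By the quotient rule, the $n$th derivatives of the first term have $L^1$ norm $O(T^n)$, so its inverse transform is $O((T/|x|)^n)$. We take $T=|x|^{1-v}$ with $v$ small, and then $n$ large. ∎

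*Proof of Theorem 1.2 assuming Proposition 2.1.* For $\theta<\theta_c$ we have $\hat G=\hat e+\hat g/\hat F$. By symmetry and Proposition 2.1(i),
$$
\hat G(0)=\frac{\hat g(0)}{\hat F(0)}+O(1),\qquad
-\Delta\hat G(0)=\frac{\hat g(0)\Delta\hat F(0)}{\hat F(0)^2}+O\Big(\frac1{\hat F(0)}\Big).
$$
Both $\hat g(0)$ and $\Delta\hat F(0)$ have positive limits as $\theta\uparrow\theta_c$, so (1.2) follows from Proposition 2.1(ii).

Now let $\theta=\theta_c$, so that $\hat F(0)=0$. Let $\alpha_*$ be the supremum of those $\alpha\in[0,d-2]$ for which $H(x)=O([\![x]\!]^{-\alpha})$. Proposition 2.1(iii) and Lemma 2.2 give
$$
\alpha_*\ge(d-2)\wedge\Big(\frac{2\alpha_*}{p'}+\frac2p\Big).
$$
If $\alpha_*<d-2$, this says that $\alpha_*(2-p)\ge2$ whenever $1<p<2\wedge\frac d4$. That is impossible for $d\ge8$, and for $d=7$ it gives the contradiction $\alpha_*\ge8$. Thus $\alpha_*=d-2$.

By Proposition 2.1(iii), $F$, $g$ and $e$ are $O([\![x]\!]^{-(d+2+\rho)})$ for every $\rho<d-6$. We apply Theorem 1.4 to (2.2), with $\rho$ close to $d-6$, and obtain (1.3). ∎

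### 2.3 Walk representation

#### 2.3.1 The polymer gas

We start from Euler's product
$$
\cosh h=\prod_{n\ge1}\big(1+\tfrac12p_nh^2\big),\qquad p_n=\frac8{\pi^2(2n-1)^2},\qquad\sum_{n\ge1}p_n=1.
$$
A *slot* is an element $a=(x,n)$ of $\mathcal S=\mathbb Z^d\times\{1,2,\dots\}$. Its site is $\bar a=x$, its index is $n$, and $p_a=p_n$. For finite $\Lambda\subset\mathcal S$, define the polynomial
$$
\Xi_\Lambda(h)=\exp\Big(\frac12\sum_{x,y}J(x-y)\partial_{h_x}\partial_{h_y}\Big)\prod_{a\in\Lambda}\big(1+\tfrac12p_ah_{\bar a}^2\big). \tag{2.3}
$$
Applied to $\prod_{x\in V}\cosh h_x$, the same operator gives $Z_V(h)$. As $\Lambda$ increases to the set of all slots over $V$, the nonnegative Taylor coefficients of $\Xi_\Lambda$ increase to those of $Z_V$. Hence $\Xi_\Lambda\to Z_V$ locally uniformly, together with all derivatives.

A *path* is a nonempty sequence $\omega=(a_1,\dots,a_m)$ of distinct slots. It starts at $\bar a_1$, ends at $\bar a_m$, and has length $|\omega|=m$ and weight
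$$
w(\omega)=\prod_{j=1}^mp_{a_j}\prod_{j=1}^{m-1}J(\bar a_{j+1}-\bar a_j).
$$
An *arm* at $x$ is either a path, with weight $w_x(\omega)=J(\bar a_1-x)w(\omega)$, or it is empty. The empty arm has weight $1$ and ends at $x$. A *fork* at $x$ is an ordered pair $Q=(\omega,\omega')$ of disjoint arms at $x$. We also regard $Q$ as the list of its $|Q|$ slots, with those of $\omega$ first. Let $h_x=i\theta_x$ with $\theta_x$ real. If the arms end at $y$ and $y'$, we set
$$
\zeta(Q)=\frac12w_x(\omega)w_x(\omega')\Big(\theta_y\theta_{y'}-\frac{J(y-y')}{|Q|+1}\Big). \tag{2.4}
$$

**Lemma 2.3.** *For finite $\Lambda$ and $a\in\Lambda$,*
$$
\Xi_\Lambda=\Xi_{\Lambda\setminus a}-p_a\sum_Q\zeta(Q)\,\Xi_{\Lambda\setminus(Q\cup a)},\qquad
-\frac{\partial\Xi_\Lambda}{\partial\theta_x}=\sum_y\sum_{\omega:x\to y}\theta_yw(\omega)\,\Xi_{\Lambda\setminus\omega}. \tag{2.5}
$$
*The first sum is over forks at $\bar a$ in $\Lambda\setminus a$, and the second is over paths in $\Lambda$.*

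*Proof.* We expand (2.3) by Wick's rule. Each slot is either unused or carries two half-edges. Each half-edge receives a factor $h$, or is joined to another half-edge by a factor $J$. The connected components are paths and cycles, and the two ways to assign the half-edges at a slot cancel its factor $\frac12$. The total weight of the components with a given set $P$ of $m$ slots is therefore
$$
\frac12\sum_{\omega=(a_1,\dots,a_m)}w(\omega)\Big(h_{\bar a_1}h_{\bar a_m}+\frac{J(\bar a_m-\bar a_1)}m\Big),
$$
where the sum is over all orderings of $P$. Indeed, a path has two orderings and a cycle has $2m$. The formula also gives the correct weights $\frac12p_ah_{\bar a}^2$ for a single slot, since $J(0)=0$, and $\frac12p_ap_bJ(\bar a-\bar b)^2$ for a cycle of length two.

For the first identity, we extract the component containing $a$ and split its ordering at $a$ into two arms. For the second, we differentiate the weight of one component and use reversal of paths. ∎

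From now on, all expressions are evaluated at a constant field $\theta_x=\theta$, after any differentiation. We fix $\varrho\in(1,1/\beta_2)$ and then $\theta_0>0$ so small that
$$
\tfrac12\theta_0^2\varrho\sum_{m,n\ge0}(m+n+1)(\beta_2\varrho)^{m+n}\le\tfrac12\wedge(1-\varrho^{-1}). \tag{2.6}
$$
We assume that $|\Omega|\ge2\theta_0^{-2}$, so that $J\le\frac12\theta_0^2$. This gives the positivity on which the proof rests:
$$
\tfrac14\theta^2w_x(\omega)w_x(\omega')\le\zeta(Q)\le\tfrac12\theta^2w_x(\omega)w_x(\omega')\qquad(\theta\ge\theta_0). \tag{2.7}
$$

For a list $Q=(b_1,\dots,b_m)$ of distinct slots, write $Q_j=\{b_1,\dots,b_j\}$. Guided by (2.5), for $\theta\ge\theta_0$ we define quantities in $[0,\infty]$ by recursion on $|\Lambda|$:
$$
r_\Lambda(a)=\mathbf 1_{a\in\Lambda}\sum_{n\ge0}\big(p_a\Phi_{\Lambda\setminus a}(\bar a)\big)^n,\qquad
r_\Lambda(Q)=\prod_{j=1}^mr_{\Lambda\setminus Q_{j-1}}(b_j),\qquad
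\Phi_\Lambda(x)=\sum_{Q\text{ fork at }x}\zeta(Q)r_\Lambda(Q). \tag{2.8}
$$
By induction, these are power series in the weights $\zeta$, and hence in $\theta-\theta_0$, whose coefficients are nonnegative and increase with $\Lambda$. We extend them to infinite $\Lambda$ by monotone limits. A superscript $A$ means that $\Lambda=\mathcal S\setminus A$, and the absence of an index means that $\Lambda=\mathcal S$. In the latter case all quantities respect the translations and symmetries of $\mathbb Z^d$.

If every $r(a)$ is finite, then (2.5) and induction show that, for finite $\Lambda$,
$$
\Xi_\Lambda\ge\prod_{a\in\Lambda}r(a)^{-1}>0,\qquad r_\Lambda(Q)=\frac{\Xi_{\Lambda\setminus Q}}{\Xi_\Lambda}\quad(Q\subset\Lambda). \tag{2.9}
$$
We set
$$
W(\omega)=w(\omega)r(\omega),\qquad W_x(\omega)=w_x(\omega)r(\omega),\qquad M=\sum_{\omega\text{ starting at }0}W(\omega).
$$

#### 2.3.2 The self-repelling walk

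Differentiation of (2.8) with respect to any parameter gives
$$
\partial\log r_\Lambda(Q)=\sum_{j=1}^{|Q|}q_j\,\partial\Phi_{\Lambda\setminus Q_j}(\bar b_j),\qquad q_j=p_{b_j}r_{\Lambda\setminus Q_{j-1}}(b_j). \tag{2.10}
$$
To iterate this identity, we define three kinds of *step* $s$ from $x$.

- An *ordinary* step is a pair $(Q,j)$, where $Q$ is a fork at $x$ and $1\le j\le|Q|$. It ends at $\bar b_j$, uses up the set $S(s)=Q_j$, and has weight $\kappa_\Lambda(s)=\zeta(Q)r_\Lambda(Q)q_j$.
- An *initial* step is defined in the same way, except that $Q$ is a path starting at $x$ and $\zeta(Q)$ is replaced by $\theta w(Q)$.
- A *terminal* step is a pair $(Q,y)$, where $Q$ is a fork at $x$ and $y$ is the end of one of its arms. It ends at $y$ and has weight $\kappa_\Lambda(s)=r_\Lambda(Q)\,\partial\zeta(Q)/\partial\theta_y$.

A *walk* $\gamma=(s_1,\dots,s_n)$ is a sequence of steps, each starting where the previous one ended. It ends at $\bar\gamma$, uses up $S(\gamma)=\bigcup_jS(s_j)$, and has weight
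$$
\kappa_\Lambda(\gamma)=\prod_{j=1}^n\kappa_{\Lambda\setminus S(s_1,\dots,s_{j-1})}(s_j).
$$
The weights are nonnegative and increase with $\Lambda$. In particular, if a walk is cut into pieces, its weight is at most the product of the weights of the pieces.

Let $H_\Lambda(x,y)$ be the total weight of the walks from $x$ to $y$ with only ordinary steps, including the empty walk. Let $\Psi_\Lambda(x,y)$ be the total weight of those consisting of ordinary steps followed by one terminal step. We write $\chi_\Lambda(x)$ and $\psi_\Lambda(x)$ for the respective sums over $y$. For $\Lambda=\mathcal S$ we write $H(y-x)$, $\Psi(y-x)$, $\chi$ and $\psi$. Finally, $\pi_0(x)$ is the total weight of the ordinary steps from $0$ to $x$.

For finite $\Lambda$, the iteration of (2.10) terminates and gives
$$
\partial_{\theta_y}\Phi_\Lambda(x)=\Psi_\Lambda(x,y),\qquad\partial_\theta\Phi_\Lambda(x)=\psi_\Lambda(x). \tag{2.11}
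$$
By (2.5) and (2.9),
$$
-\partial_{\theta_x}\log\Xi_\Lambda=\sum_y\sum_{\omega:x\to y}\theta_yw(\omega)r_\Lambda(\omega).
$$
We differentiate once more and take monotone limits. Whenever $M<\infty$, so that $Z_V(i\theta)>0$ by Lemma 2.4(i) below, this proves the monotonicity in Theorem 1.2(i). It also gives $\mu=\theta M$, $\mu'=\sum_xG(x)$, and
$$
G(x)=P(x)+\sum_{s\text{ initial from }0}\kappa(s)\Psi^{S(s)}(\bar s,x),\qquad P(x)=\sum_{\omega:0\to x}W(\omega). \tag{2.12}
$$

**Lemma 2.4.** *Let $\theta\ge\theta_0$.*

*(i) If $M\le K$, then $\theta<\frac\pi2$, $r(a)\lesssim1$, and $Z_V(i\theta)>0$. Moreover,*
$$
\sum_{\omega\text{ starting at }0}e^{c|\omega|}W(\omega)\lesssim1,\qquad\kappa(s)\lesssim W_x(\omega)W_x(\omega') \tag{2.13}
$$
*for an ordinary or terminal step with fork $(\omega,\omega')$ at $x$. An initial step with path $\omega$ has $\kappa(s)\lesssim W(\omega)$.*

*(ii) $\pi_0(x)\gtrsim D(x)$ and $\hat\pi_0(0)\gtrsim M$. At $\theta=\theta_0$ we have $M\lesssim1$ and $\hat\pi_0(0)\le\frac12$. Also, $Z_V(i\theta')>0$ for $|\theta'|\le\theta_0$.*

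*(iii) The set of $\theta\ge\theta_0$ at which $M$ and $\chi$ are both finite is a nonempty interval $[\theta_0,\theta_c)$. On its compact subsets, $H$ decays exponentially, uniformly in $\theta$.*

*Proof.* (i) Paths of length one give $p_ar(a)\le K$. Finiteness of $r(a)$ implies $\frac12p_1\theta^2<1$, that is, $\theta<\frac\pi2$. By (2.7) and monotonicity, $\Phi\le\frac12\theta^2(1+K)^2$. The identity $r(a)=1+p_ar(a)\Phi^{\{a\}}(\bar a)$ now gives first $r(a)\lesssim1$ and then $r(a)\le1+Cp_a$. Hence $Z_V(i\theta)\ge e^{-C|V|}$ by (2.9). The bounds on $\kappa$ follow from monotonicity.

Let $m_n$ be $\beta$ times the contribution to $M$ from paths of length $n$. Then $m_{n+n'}\le m_nm_{n'}$ and $\sum_nm_n\le K$. Some $n\le2K+1$ therefore has $m_n\le\frac12$, and the exponential bound follows.

(ii) Ordinary steps whose fork is a single slot of index $1$ give $\pi_0\gtrsim D$. Write $M=M_0+M_1$, where $M_1$ comes from the paths containing a slot of index $1$. Appending such a slot to a path that has none shows that $M_1\ge\beta p_1M_0$. Steps with fork $(\omega,\varnothing)$ and $b_j$ of index $1$ show that $\hat\pi_0(0)\ge\frac14\theta_0^2\beta p_1M_1$. Thus $\hat\pi_0(0)\gtrsim M$.

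At $\theta_0$, induction in (2.8) using (2.6) gives $r_\Lambda(a)\le\varrho$. This implies $M\lesssim1$ and, again by (2.6), $\hat\pi_0(0)\le\frac12$. For $|\theta'|\le\theta_0$, the weights (2.4) are bounded in absolute value by those at $\theta_0$. The series (2.8) then converge absolutely, and the lower bound in (2.9) holds with $r$ evaluated at $\theta_0$. So $Z_V(i\theta')>0$.

(iii) The set is an interval by monotonicity. It contains $\theta_0$, since $H\le\sum_n\pi_0^{*n}$. Fix $\theta$ in the set; constants in the rest of this proof may depend on $\theta$. Let a superscript $[t]$ indicate that $\zeta(Q)$ is replaced by $e^{t(|Q|+1)}\zeta(Q)$. We claim that there are small $t,v>0$ such that
$$
\Phi_\Lambda^{[t]}(x)\le\Phi_\Lambda(x)+v\chi_\Lambda(x) \tag{2.14}
$$
for all finite $\Lambda$.

Suppose that this holds for smaller sets. For $Q\subset\Lambda$, let $u_j=vq_j\chi_{\Lambda\setminus Q_j}(\bar b_j)$, so that $u_j\le Cv$. Then
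$$
e^{t(|Q|+1)}\frac{r_\Lambda^{[t]}(Q)}{r_\Lambda(Q)}\le\frac{e^{t(|Q|+1)}}{\prod_j(1-u_j)}
\le1+\sum_ju_j+C(t+v^2)(|Q|+1)^2e^{C(t+v)|Q|}.
$$
We multiply by $\zeta(Q)r_\Lambda(Q)$ and sum. By (2.13) and the decomposition of a walk at its first step,
$$
\Phi_\Lambda^{[t]}(x)\le\Phi_\Lambda(x)+v(\chi_\Lambda(x)-1)+C(t+v^2).
$$
This proves (2.14) if $t=v^2$ and $v$ is small.

By (2.13) and (2.14), $M^{[t]}<\infty$. Iterating (2.10), and keeping only the empty fork in the final term, gives $\partial_t\Phi_\Lambda^{[t]}\ge\frac12\theta^2\chi_\Lambda^{[t]}$. With (2.14) and monotonicity in $t$, this shows that $\chi^{[t/2]}<\infty$. The forks in a walk from $0$ to $x$ contain at least $|x|/R$ slots, so
$$
H^{[t/4]}(x)\le e^{-t|x|/(4R)}\chi^{[t/2]}.
$$
Finally, for $\theta'$ slightly larger than $\theta$, the weights $\zeta$ at $\theta'$ are at most $\zeta^{[t/4]}$. So the interval is open on the right, and the decay is locally uniform. ∎

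### 2.4 Proof of Proposition 2.1

#### 2.4.1 The expansion

Let $\gamma$ be a walk consisting of $\gamma^-$ followed by a last step $s$. For finite $A$, define
$$
\Gamma^A(\gamma)=\kappa^A(\gamma^-)\big[\kappa^{S(\gamma^-)}(s)-\kappa^{A\cup S(\gamma^-)}(s)\big]\ge0.
$$
We telescope the difference of the products $\kappa(\gamma)$ and $\kappa^A(\gamma)$. For $\theta<\theta_c$, this gives
$$
\begin{aligned}
H^A(x,y)&=H(y-x)-\sum_\gamma\Gamma^A(\gamma)H^{S(\gamma)}(\bar\gamma,y),\\
\Psi^A(x,y)&=\Psi(y-x)-\sum_\gamma\Gamma^A(\gamma)\Psi^{S(\gamma)}(\bar\gamma,y)-\sum_{\gamma'}\Gamma^A(\gamma').
\end{aligned} \tag{2.15}
$$
Here $\gamma$ runs over nonempty walks from $x$ with only ordinary steps, and $\gamma'$ runs over the walks in the definition of $\Psi(x,y)$.

A *chain* of order $N$ is a sequence $(\gamma_0,\dots,\gamma_N)$ of consecutive nonempty walks, in which $\gamma_0$ is a single step from $0$. Its weight is
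$$
\kappa(\gamma_0)\prod_{n=1}^N\Gamma^{S(\gamma_{n-1})}(\gamma_n). \tag{2.16}
$$
Let $\pi_N(x)$ be the total weight of the chains of order $N$ which end at $x$ and have only ordinary steps. We define $\pi_N^{\rm i}$, $\pi_N^{\rm t}$ and $\pi_N^{\rm it}$ in the same way, but with the first step initial, the last step terminal, or both. By convention, $\pi_0^{\rm it}=P$. We write $\pi_N^\bullet$ for any of the four functions.

Let
$$
f(\theta)=M\vee\|H\|_{13/9}\vee R^{-2}\big\||x|^2H\big\|_{5/2},\qquad\varepsilon=|\Omega|^{-1/78}.
$$
The exponents $\frac{13}9$ and $\frac52$ are chosen to be slightly less than $\frac32$ and $3$. The next proposition is proved in Section 2.5.

**Proposition 2.5.** *Suppose that $f(\theta)\le K$, and let $N\ge1$.*

*(a) $\sum_x(1+|x|^2/R^2)\pi_N^\bullet(x)\le(C\varepsilon)^N$.*

*(b) The sum of $\Gamma^A(\gamma_1)\prod_{n=2}^N\Gamma^{S(\gamma_{n-1})}(\gamma_n)$ over consecutive walks from any given site, with all steps ordinary except possibly a terminal last step, is at most $|A|(C\varepsilon)^N$.*

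*(c) If $\chi<\infty$, then the sum over chains of order $N$ of $\chi^{-1}$ times the absolute $\theta$-derivative of (2.16) is at most $(C\varepsilon)^N$.*

*(d) If $H(x)=O([\![x]\!]^{-\alpha})$ with $\alpha\ge0$, then $\pi_N^\bullet(x)=O(N^{2\alpha+2}(C\varepsilon)^N[\![x]\!]^{-2\alpha})$ uniformly in $N$, where $C$ does not depend on $\alpha$.*

*In (a)–(c), the summands have majorants which increase with $\theta$ and whose sums obey the same bounds, also when $\chi=\infty$.*

#### 2.4.2 The bootstrap

The following lemma is an $\ell^p$ form of the deconvolution estimates in [18]. Its constant is independent of the dimension, which allows us to include the nearest-neighbour model.

**Lemma 2.6.** *Let $d\ge7$. Suppose that $F$ is symmetric, that $\sum_x(1+|x|^2/R^2)|F(x)|\le K_1$, and that $\hat F\ge\mathcal E/K_1$. If $H\ge0$ is summable and $F*H=\delta$, then $\|H\|_{13/9}$ and $R^{-2}\||x|^2H\|_{5/2}$ are bounded in terms of $K_1$ alone.*

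*Proof.* By symmetry, $\sum_x\sin^2(k\cdot x)|F(x)|\le K_1\mathcal E(k)$. The Cauchy–Schwarz inequality then gives $|\nabla\hat F|^2\lesssim R^2\mathcal E$. Also $|\Delta\hat F|\lesssim R^2$, so
$$
|\Delta\hat H|\le\frac{|\Delta\hat F|}{\hat F^2}+\frac{2|\nabla\hat F|^2}{\hat F^3}\lesssim\frac{R^2}{\mathcal E^2}.
$$
The number $|k|^2/d$ is the average of $\frac17\sum_{j\in I}k_j^2$ over all sets $I$ of seven coordinates. Since $\frac{20}3<7$, Jensen's inequality shows that the mean of $\mathcal E^{-10/3}$ over $\mathbb T^d$ is bounded uniformly in $d$. By the Hausdorff–Young inequality,
$$
\big\||x|^2H\big\|_{5/2}\le\|\Delta\hat H\|_{5/3}\lesssim R^2. \tag{2.17}
$$

Let $\xi\in\mathbb R^d$ have independent coordinates, each a sum of two independent uniform variables on $[-1,1]$. For $u\ge1$, let $k=\xi/(uR)$. The function $x\mapsto\mathbb Ee^{ik\cdot x}$ is nonnegative, and it is at least $\frac23$ when $|x|\le uR$. With the same use of Jensen's inequality,
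$$
\sum_{|x|\le uR}H(x)\lesssim\mathbb E\hat H(k)\lesssim1+u^2\,\mathbb E\frac d{|\xi|^2}\lesssim u^2. \tag{2.18}
$$
By (2.17), (2.18) and Hölder's inequality,
$$
\sum_{uR/2<|x|\le uR}H(x)^{13/9}\lesssim(u^2)^{19/27}(u^{-5})^{8/27}=u^{-2/27}.
$$
We sum over dyadic $u$, and use (2.18) for $|x|\le R$. ∎

*Proof of Proposition 2.1 assuming Proposition 2.5.* We take $\theta_c$ from Lemma 2.4(iii), and set
$$
F=\delta-\sum_{N\ge0}(-1)^N\pi_N,\quad g^{\rm i}=\sum_{N\ge0}(-1)^N\pi_N^{\rm i},\quad g^{\rm t}=\sum_{N\ge0}(-1)^N\pi_N^{\rm t},\quad e=\sum_{N\ge0}(-1)^N\pi_N^{\rm it}.
$$

*Uniform bounds.* Suppose that $\theta\in[\theta_0,\theta_c)$ and $f(\theta)\le2K$, and that $\varepsilon$ is sufficiently small in terms of $K$. We separate the first step in $H$, in $\Psi$ and in (2.12), and then iterate (2.15). The remainders tend to zero in $\ell^1$, by Proposition 2.5(a) and the finiteness of $\chi$. Thus
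$$
F*H=\delta,\qquad F*\Psi=g^{\rm t},\qquad G=e+g^{\rm i}*\Psi=e+g^{\rm i}*g^{\rm t}*H. \tag{2.19}
$$

Since $\hat F(0)=1/\chi>0$, we have $\hat\pi_0(0)\le2$. Lemma 2.4(ii) now bounds $M$ independently of $K$. By (2.13) and Proposition 2.5(a), $\sum_x(1+|x|^2/R^2)|F(x)|$ is then also bounded independently of $K$. By symmetry, $\sum_x(1-\cos k\cdot x)\pi_N(x)\le2(C\varepsilon)^N\mathcal E(k)$. Together with $\pi_0\gtrsim D$ and (2.1), this gives
$$
\hat F(k)-\hat F(0)\ge c\,\mathcal E(k),
$$
with $c$ independent of $K$. Lemma 2.6 therefore shows that $f(\theta)\le K_2$, with $K_2$ independent of $K$.

Lemma 2.4 and $H\le\sum_n\pi_0^{*n}$ also give a uniform bound on $f(\theta_0)$. We fix $K$ larger than this bound and $K_2$, and then take $|\Omega|$ large. By Lemma 2.4(iii), $f$ is continuous on $[\theta_0,\theta_c)$, and we have shown that it avoids $(K,2K]$. Hence $f\le K$ there. By monotone convergence, $f(\theta_c)\le K$ as well. In particular $M(\theta_c)<\infty$, so $\chi\uparrow\infty$ as $\theta\uparrow\theta_c$.

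*Proof of (2.2), (i) and (iii).* Let $g=g^{\rm i}*g^{\rm t}$. Each chain weight converges as $\theta\uparrow\theta_c$, and the majorants at $\theta_c$ are summable. This gives the convergence in (i). One-slot paths and the empty fork give
$$
\hat g^{\rm i}(0)\ge\theta_0p_1^2-C\varepsilon,\qquad\hat g^{\rm t}(0)\ge\theta_0-C\varepsilon,
$$
so $\hat g(0)\gtrsim1$.

Equation (2.2) holds for $\theta<\theta_c$ by (2.19). It extends to $\theta_c$ by monotone convergence on the left and dominated convergence on the right. For the same reason, $H$ is the inverse transform of $1/\hat F$ at $\theta_c$. Part (iii) now follows from Proposition 2.5(d), since the terms of order zero decay exponentially. Theorem 1.2(i) follows from Lemma 2.4, the derivation of (2.12), and the finiteness of (2.2).

*Proof of (ii).* We sum the second identity in (2.15) over $y$ and iterate. Since $\psi=\chi\hat g^{\rm t}(0)$, Proposition 2.5(b) gives
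$$
\psi^A(x)=\chi\hat g^{\rm t}(0)\big(1+T^A(x)\big)+\tilde T^A(x),\qquad|T^A(x)|+|\tilde T^A(x)|\lesssim|A|\varepsilon. \tag{2.20}
$$
Here $T^A(x)$ and $\tilde T^A(x)$ are the alternating series of the sums in (b), with ordinary and terminal last steps respectively. They converge as $\theta\uparrow\theta_c$, by dominated convergence. Thus $\chi^{-1}\psi^A(x)$ converges for each finite $A$ and each $x$. By (2.11),
$$
\partial_\theta r^A(b)=p_br^A(b)^2\psi^{A\cup b}(\bar b). \tag{2.21}
$$
Each chain weight is a polynomial in $\theta$ and finitely many $r^A(b)$, so $\chi^{-1}$ times its derivative converges. We use Proposition 2.5(c), and (2.22) below for $N=0$, to differentiate term by term and to apply dominated convergence. This shows that $-\chi^{-1}\partial_\theta\hat F(0)$ has a finite limit $\lambda$.

The terms with $N\ge1$ contribute at most $C\varepsilon$ in absolute value to $\lambda$. Every step contributes nonnegatively to $\partial_\theta\hat\pi_0(0)$. A step whose fork is the single slot $b=(y,1)$ has weight $\zeta p_1r(b)^2$, with $\zeta\gtrsim D(y)$. By (2.20), $\psi^{\{b\}}(y)\gtrsim\chi$. It follows from (2.21) that $\partial_\theta\hat\pi_0(0)\gtrsim\chi$, so $\lambda>0$ when $\varepsilon$ is small.

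Finally, $\chi^{-1}=\hat F(0)$, so $\partial_\theta(\hat F(0)^2)\to-2\lambda$. Since $\hat F(0)\to0$, integration gives (ii). ∎

### 2.5 Proof of Proposition 2.5

We assume that $f(\theta)\le K$. Define
$$
U=H*\tau,\qquad\tau(y)=\delta(y)+\sum_{\omega,\omega'}(|\omega|+|\omega'|)^2W_0(\omega)W_0(\omega'),
$$
where the sum is over pairs of arms at $0$ of which at least one has a slot at $y$. Then $U$ is symmetric and increases with $\theta$, and $\delta\le H\le U\le U*U$. By (2.13), $\sum_ye^{c|y|/R}\tau(y)\lesssim1$.

The next lemma bounds the effect of deleting one slot.

**Lemma 2.7.** *Let $s$ be an ordinary or terminal step with fork $Q$, let $A$ be finite, and let $a$ be a slot. Then*
$$
0\le\partial_\theta\kappa^A(s)\lesssim\chi(|Q|+1)\kappa(s), \tag{2.22}
$$
$$
0\le\kappa^A(s)-\kappa^{A\cup a}(s)\lesssim\kappa(s)\sum_{b\in Q}U(\bar b-\bar a), \tag{2.23}
$$
$$
\big|\partial_\theta\big(\kappa^A(s)-\kappa^{A\cup a}(s)\big)\big|\lesssim\chi(|Q|+1)\kappa(s)\sum_{b\in Q}(U*U)(\bar b-\bar a). \tag{2.24}
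$$
*In (2.22) and (2.24) we assume that $\chi<\infty$. The bound (2.22) also holds for initial steps.*

*Proof.* For finite $\Lambda$, let $Y_\Lambda(x)=\Phi_\Lambda(x)-\Phi_{\Lambda\setminus a}(x)$. For $b\in\Lambda\setminus a$,
$$
r_\Lambda(b)-r_{\Lambda\setminus a}(b)=p_br_\Lambda(b)r_{\Lambda\setminus a}(b)Y_{\Lambda\setminus b}(\bar b)\le p_br_\Lambda(b)^2Y_{\Lambda\setminus b}(\bar b). \tag{2.25}
$$
In (2.8), the forks containing $a$ contribute at most $C\tau(\bar a-x)$ to $Y_\Lambda(x)$. For the other forks, we telescope the product and use (2.25). The result is
$$
Y_\Lambda(x)\le C\tau(\bar a-x)+\sum_{s\text{ ordinary from }x}\kappa_\Lambda(s)Y_{\Lambda\setminus S(s)}(\bar s).
$$
Iteration gives $Y_\Lambda(x)\lesssim U(\bar a-x)$. After taking limits, we obtain
$$
0\le r^A(b)-r^{A\cup a}(b)\lesssim U(\bar b-\bar a). \tag{2.26}
$$
This also holds for $b=a$, since $U(0)\ge1$.

The weight $\kappa^A(s)$ is a product of at most $|Q|+1$ factors $r^{A\cup B}(b)$, where $b\in Q\setminus B$, and a prefactor with bounded logarithmic derivative. Each $b$ occurs at most twice, and each factor is at least $1$ when $A$ is empty. So (2.26) implies (2.23). Similarly, (2.21) and $\psi\lesssim\chi$ imply (2.22).

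Next we telescope the walk weights in $\psi^A(x)-\psi^{A\cup a}(x)$, as in (2.15), and use (2.23). The part before the distinguished step contributes $H$, and the part after it contributes at most $C\chi$. Thus
$$
0\le\psi^A(x)-\psi^{A\cup a}(x)\lesssim\chi\,(H*\tau*U)(\bar a-x)=\chi\,(U*U)(\bar a-x).
$$
With (2.21) and (2.26), this bounds the derivative of the difference in (2.26) by $C\chi(U*U)(\bar b-\bar a)$. The product rule then gives (2.24). ∎

*Proof of Proposition 2.5.* We bound the chains by the ladders of Appendix A.

*Reduction to ladders.* Let $s_n$ be the last step of $\gamma_n$. We apply (2.23) successively to the slots of $S(\gamma_{n-1})$ and obtain
$$
\Gamma^{S(\gamma_{n-1})}(\gamma_n)\lesssim\kappa(\gamma_n^-)\kappa(s_n)\sum_{a_{n-1}\in S(\gamma_{n-1})}\ \sum_{b_n}U(\bar b_n-\bar a_{n-1}),
$$
where $b_n$ runs over the fork of $s_n$. For $n<N$, let $t_n$ be the step of $\gamma_n$ which uses up $a_n$, and let $t_N=s_N$. Note that $t_0=s_0$. We call the steps $s_n,t_n$ *marked*. Summation over a stretch of unmarked steps gives at most $H\le U$. For $1\le n\le N$, we are left with the following lines:

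- a line $U$ from the end of $s_{n-1}$ to the start of $t_n$;
- a line $U$ from the slot $a_{n-1}$ of $t_{n-1}$ to the slot $b_n$ of $s_n$;
- if $t_n\ne s_n$, a line $U$ from the end of $t_n$ to the start of $s_n$.

Fix the *shapes*, meaning the marked steps modulo translation, their selected slots, and the set of $n$ for which $t_n=s_n$. Let $\ell$ be the total number of slots in the marked steps. There are at most $2N$ marked steps, so (2.13) implies that the sum over shapes of their weight times $e^{c\ell}$ is at most $C^N$.

For fixed shapes, the sum over positions is a ladder with rails $s_0,t_1,s_2,\dots$ and $t_0,s_1,t_2,\dots$. If $t_n=s_n$ with $0<n<N$, the corresponding rung is $\delta$, which we bound by $U$. Every line is a translate of $U$ by a vector of length at most $CR\ell$. The endpoint $x$ differs from the last vertex of the ladder by such a vector.

*Small factors.* Before using this bound, we perform one additional summation for each $n\ge1$. In the bound (2.13) on $\kappa(s_n)$, the first increment of each nonempty arm has weight $\beta D$, independently of the rest of the shape. One line arrives at the base of the fork. At most three other objects are attached to the fork:

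- the line at $b_n$;
- the line at $a_n$, if $t_n=s_n$ and $n<N$;
- the outgoing line if $n<N$, or the endpoint $x$ if $n=N$.

If all these objects lie on one arm, we take the first site of that arm as the position of $s_n$. Summation over its first increment then convolves the arriving line with $D$. Otherwise, some nonempty arm carries exactly one object, and that object can be chosen to be a line; for $n=N$ we take the arm of $b_N$. Summation over the first increment of that arm convolves that line with $D$.

A line has only two ends, so at least $N/2$ different lines are convolved with $D$. We call these lines *smoothed*. Since $\|D\|_p=|\Omega|^{-(1-1/p)}$, Young's inequality and $f(\theta)\le K$ give
$$
\begin{aligned}
\|U\|_{3/2}+\|U*U\|_3+R^{-2}\big\||x|^2U\big\|_3&\lesssim1,\\
\|U*D\|_{3/2}+\|U*U*D\|_3+R^{-2}\big\||x|^2(U*D)\big\|_3&\lesssim|\Omega|^{-1/39}=\varepsilon^2.
\end{aligned} \tag{2.27}
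$$
A second convolution with $D$ preserves the latter bound.

*Proof of (a) and (b).* Lemma A.1(i), (2.27) and $\|\cdot\|_3\le\|\cdot\|_{3/2}$ show that each ladder has $\ell^1$ norm at most $(C\varepsilon)^N$, uniformly in the translations. Summation over shapes proves (b) and the unweighted part of (a).

For the second moment, $|x|^2$ is at most $CR^2\ell^2$ plus $2N$ times the sum of the squared increments along one rail. Each squared increment is a weight on one line, which we estimate in $\ell^3$. By (2.27), this costs an extra factor at most $CR^2\ell^2$, whether or not the line is smoothed. This proves (a).

*Proof of (c).* We apply the product rule to (2.16). If the derivative falls on an unmarked step, then by (2.22) one line $H$ is replaced by $C\chi H*\tau*H\le C\chi U*U$. If it falls on a marked step outside a difference factor, we gain a factor $C\chi\ell$. If it falls on a difference factor, then by (2.24) one line $U$ is replaced by $C\chi\ell\,U*U$. In every case at most one line is changed, and we estimate that line in $\ell^3$. Lemma A.1(i) and (2.27) give (c).

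All the majorants used in (a)–(c) are built from $\kappa$ and $U$, which increase with $\theta$. The bounds on their sums use only $f(\theta)\le K$.

*Proof of (d).* Since $\tau$ decays exponentially, $U(x)=O([\![x]\!]^{-\alpha})$, and the same is true after convolution with $D$. We distribute one factor $[\![x]\!]^\alpha$ along each rail, using
$$
[\![y_1+\dots+y_N]\!]^\alpha\le N^\alpha\sum_{n=1}^N[\![y_n]\!]^\alpha.
$$
This gives $N^2$ terms, each with one weighted line on each rail. The weighted lines are bounded in $\ell^\infty$, at the cost of a fixed power of $\ell$. At least $N/2-2$ of the other lines are smoothed. Lemma A.1(ii) and summation over shapes now give (d). The power of $\ell$ and the factor $\varepsilon^{-4}$ affect only the constant in $O(\cdot)$. ∎

## Appendix A: Ladder diagrams

Let $a_1,\dots,a_N$ and $b_1,\dots,b_N$ (the two rails) and $c_1,\dots,c_{N-1}$ (the rungs) be nonnegative functions on $\mathbb Z^d$, which we call lines. With $u_0=v_0=0$ and $u_N=v_N=x$, the *ladder* is
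$$
\mathcal L(x)=\sum_{u_1,v_1,\dots,u_{N-1},v_{N-1}}\ \prod_{n=1}^Na_n(u_n-u_{n-1})b_n(v_n-v_{n-1})\prod_{n=1}^{N-1}c_n(u_n-v_n).
$$

**Lemma A.1.** *(i) For any choice of one line, $\|\mathcal L\|_1$ is at most the $\ell^3$ norm of that line times the product of the $\ell^{3/2}$ norms of the others.*

*(ii) For any choice of one line on each rail, $\|\mathcal L\|_\infty$ is at most the product of their $\ell^\infty$ norms and the $\ell^{3/2}$ norms of the others.*

*Proof.* (i) Let $B_n(z)=\sum_ya_n(y+z)b_n(y)$. In the variables $u_n-v_n$, the sum $\|\mathcal L\|_1$ is computed by starting from $\delta$, alternately convolving with $B_n$ and multiplying by $c_n$, and evaluating at $0$. Young's inequality gives $\|B_n\|_3\le\|a_n\|_{3/2}\|b_n\|_{3/2}$.

Before the chosen line, we regard convolution as a map $\ell^1\to\ell^3$ and multiplication as a map $\ell^3\to\ell^1$. After it, we regard them as maps $\ell^{3/2}\to\ell^\infty$ and $\ell^\infty\to\ell^{3/2}$. A chosen rail line bounds its $B_n$ in $\ell^\infty$, giving a map $\ell^1\to\ell^\infty$. A chosen rung gives a map $\ell^3\to\ell^{3/2}$. In either case the maps compose to give the claim.

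(ii) We bound the two chosen lines by their suprema. Let $\mathsf A,\mathsf B,\mathsf C$ be the products of the remaining $a$, $b$ and $c$ lines. By Hölder's inequality,
$$
\sum\mathsf{ABC}\le\Big(\sum(\mathsf{AB})^{3/2}\Big)^{1/3}\Big(\sum(\mathsf{BC})^{3/2}\Big)^{1/3}\Big(\sum(\mathsf{CA})^{3/2}\Big)^{1/3}.
$$
Any two of the three families form a spanning forest of the ladder, with one tree rooted at $0$ and one at $x$. Each sum on the right therefore factorises over its lines, by summing from the leaves. Each line occurs in two of the sums, and the claim follows. ∎
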